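# Torsion growth at the volume rate in regular covers of hyperbolic 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every orientable finite-volume hyperbolic 3-manifold $M$ has a cofinal tower of regular finite covers in which the torsion of the first integral homology grows exponentially, at rate exactly $\operatorname{vol}(M)/6\pi$.

## 1. Introduction

Write $t(\Gamma)=|H_1(\Gamma;\mathbb Z)_{\rm tors}|$.

**Theorem.** *Let $G<\mathrm{PSL}(2,\mathbb C)$ be a lattice that is uniform or torsion-free. There is a chain $G>G_1>G_2>\cdots$ of finite-index normal subgroups of $G$, with trivial intersection, such that*
$$\lim_{n\to\infty}\frac{\log t(G_n)}{[G:G_n]}=\frac{\operatorname{vol}(\mathbb H^3/G)}{6\pi}.$$
*The chain can be chosen so that every finite-index subgroup of $G$ contains some $G_n$.*

**Previous results.** This limit was conjectured by Bergeron and Venkatesh for congruence towers [BV], and in greater generality by Lück [Lü2] and Lê [Le2].

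- Lê proved that $\operatorname{vol}/6\pi$ bounds the upper limit along every exhausting normal chain [Le2].
- Liu constructed exhausting chains with some positive growth rate in every uniform lattice [Li1]. They are neither normal nor Benjamini–Schramm convergent to $\mathbb H^3$.
- Exact rates are known for strongly acyclic coefficients [BV] and for abelian covers of a fixed manifold [Le1].
- In the negative direction, Guo constructed cofinal towers of link complements with no torsion [Guo]. Kammeyer disproved the general determinant approximation conjecture [Ka].

To my knowledge, even a positive lower bound was unknown for any exhausting normal chain in any lattice of $\mathrm{PSL}(2,\mathbb C)$.

**What is new.** The theorem gives the sharp lower bound along a normal chain, and so proves the existence form of the conjecture for all these lattices. It makes no claim about arbitrary chains or congruence chains.

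**Outline.** Let $A$ be the transition matrix of a Markov partition for a fibration. Torsion in large abelian covers is governed by the Mahler measure of $\det(1-A)$. The volume is given by the Fuglede–Kadison determinant of the same matrix. The difficulty is that a few tiny singular values could make the first much smaller than the second.

We build a cover that consists mostly of a long cyclic slab, whose ends are joined by boundedly many thin tubes of flow lines. Passing to a face of the Newton polytope discards the other connections. In suitable further regular covers, the lifted tubes carry independent phases. An inequality of Gurvits then bounds the average over these phases by a quantity that ignores small singular values.

Faces of Alexander polynomials were used by Hadari [Had] and Liu [Li2] to find homological eigenvalues off the unit circle. Diluting a bounded defect in a long cyclic cover is an idea from [Li1]. Section 6 adapts Kalman's decomposition from linear control theory.

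## 2. Tools

### 2.1 Groups

Let $G$ be a uniform lattice. We use the following facts.

- $G$ is hyperbolic and virtually compact special. It is virtually the group of a fibered manifold with $b_1\ge2$ [Ag].
- Finitely generated subgroups are separable [Ag]. By tameness, they are quasiconvex unless they are virtual fiber groups.
- Every infinite-order element has a power that generates a retract of a finite-index subgroup [HW].
- The product of two quasiconvex subgroups is separable [Mi].

**Lemma 1.** *Let $H,S_1,\dots,S_k<G$ be quasiconvex, with $H\cap S_i=1$ for all $i$. Every finite-index subgroup $G_*$ contains a finite-index subgroup $\Gamma'\lhd G$ such that the images of $H$ and $S_i$ in $G/\Gamma'$ meet trivially for all $i$.*

*Proof.* Let $\mathcal Q$ be a finite collection of quasiconvex subgroups of a virtually compact special hyperbolic group, not all finite. It has finite height. It induces an almost malnormal quasiconvex peripheral structure, relative to which its members are full. For Dehn fillings whose filling kernels are sufficiently deep finite-index subgroups of the peripheral groups, the following hold.

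1. The quotient is hyperbolic, and the image of $\mathcal Q$ is a quasiconvex collection of smaller height ([Ag, Appendix], [GM, §6]).
2. The quotient is virtually compact special, by the Malnormal Special Quotient Theorem [Wi].
3. Members of $\mathcal Q$ that meet trivially have images that meet trivially. This is [GM, Theorem 6.4] with $n=2$, $p_1=p_2=1$, and both excluded sets equal to $\{1\}$.

We may assume that $G_*$ is normal. Apply such fillings repeatedly to $\{H,S_1,\dots,S_k\}$, always choosing the kernels inside the image of $G_*$. After finitely many steps all members have finite image. Residual finiteness of the last quotient finishes the proof. ∎

### 2.2 Operators

Let $\Gamma$ be the group of a closed hyperbolic manifold with fibered class $\psi$. Let $\mathcal U(\Gamma)$ be the algebra of operators affiliated with its von Neumann algebra. For a matrix $X$ over $\mathcal U(\Gamma)$, let $s_x(X)$, $x>0$, be its generalized singular numbers, where the $n\times n$ identity has trace $n$. Put
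$$L_\delta(X)=\int_0^\delta\log^+s_x(X)\,dx,\qquad L=L_\infty .$$
By [FK],
$$L_\delta(XY)\le L_\delta(X)+L_\delta(Y),\qquad s_{x+y}(X+Y)\le s_x(X)+s_y(Y).$$

On square matrices with $L<\infty$, the Fuglede–Kadison determinant $\operatorname{Det}$ is multiplicative. It is also multiplicative over the diagonal blocks of a block triangular matrix [HS]. Define
$$h(X)=\int_{|z|=1}\log\operatorname{Det}(1-zX),$$
using normalized Haar measure. Factoring $1-z^mX^m$ gives, for $X$ of size $n$,
$$m\,h(X)=h(X^m)\le L(X^m)+n\log2. \tag{1}$$

The division closure $\mathcal D$ of $\mathbb Q\Gamma$ in $\mathcal U(\Gamma)$ is a division ring, by Linnell's theorem. It embeds in a skew Laurent series ring graded by $\psi$ [Lü1, Ch. 10]. Each element of $\mathcal D$ is an entry of the inverse of a matrix over $\mathbb Q\Gamma$, and such a matrix has positive determinant [Lü1, Ch. 13]. Hence $L<\infty$ for all matrices over $\mathcal D$.

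## 3. Reduction to a Mahler measure

### 3.1 The symbolic model

Let $M=\mathbb H^3/\Gamma$ be closed and fibered, with class $\psi$ and monodromy $f\colon\Sigma\to\Sigma$. Call the unstable direction horizontal. Choose a Markov partition $\mathcal R$ with singularities at corners, whose vertical and horizontal boundaries $\partial^s$ and $\partial^u$ consist of initial segments of prongs [FLP, Exposé 10].

Lift $f^{-n}\mathcal R$ to a tiling of the plane $\tilde\Sigma$. Its rectangles are the *tiles of level $n$*. They have bounded geometry in a singular flat metric $d_n$. The group $\Gamma$ permutes the tiles freely, shifting levels by $\psi$.

Let $\tilde\Phi$ be the directed graph whose vertices are the tiles, with an edge $u\to v$ when $v$ is one level above $u$ and their interiors meet. The tiles of a directed path from $u$ to $v$ intersect in the rectangle $u\cap v$, which has the full height of $u$ and the full width of $v$. In particular, **two tiles are joined by at most one directed path**.

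The finite graph $\Phi=\tilde\Phi/\Gamma$ is strongly connected. Draw $\tilde\Phi$ equivariantly in $\mathbb H^3$. The level is coarsely Lipschitz, so directed paths are uniform quasigeodesics. All of this lifts to finite covers. Below, paths and cycles in these graphs are always directed.

Orient the horizontal direction in each tile equivariantly. Give an edge the sign $+$ if the two orientations agree, and $-$ otherwise. Fix a lift $\tilde v$ of each vertex of $\Phi$. A path from $g\tilde u$ to $g'\tilde v$ has *weight* $\pm g^{-1}g'$, where the sign is the product of its edge signs. Let $A$ be the matrix of edge weights, with entries in $\mathbb Z\Gamma$.

Suppose a finite directed graph $\Psi$ maps to $\Phi$. The sum of the weights of all paths between two vertices of $\Psi$ converges as a Laurent series to an entry of $(1-A_\Psi)^{-1}$. It therefore lies in $\mathcal D$.

The matrix $A$ is the degree-one part of a chain model for $f$. To see this, let $X_0$ be $\partial^s$ without its free endpoints, and let $X_1$ be the union of $X_0$ and the open rectangles. The filtration $X_0\subset X_1\subset\Sigma$ is $f$-invariant. Its relative homology groups are free, in degrees $0,1,2$ respectively, on the components of $X_0$, the rectangles, and the arcs of $\partial^u\setminus X_0$.

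The map $f$ sends each component of $X_0$ into a single component, and $f^{-1}$ sends each arc into a single arc. So degrees $0$ and $2$ contribute only factors $1\pm g$ with $\psi(g)>0$. These have determinant $1$. The formula for the $L^2$-torsion of a hyperbolic manifold [LS] therefore gives
$$\log\operatorname{Det}(1-A)=\operatorname{vol}(M)/6\pi. \tag{2}$$

For $\Gamma'<\Gamma$ of finite index, define
$$\mu(\Gamma')=\int\log|\det(1-A^\chi)|\,d\chi .$$
Here $\chi$ runs over the unitary characters of $H_1(\Gamma')/\text{torsion}$, and $A^\chi$ is the image of $A$ in the representation induced from $\chi$. Equivalently, $A^\chi$ is the signed adjacency matrix of $\tilde\Phi/\Gamma'$ twisted by $\chi$.

**Proposition 2.** *Suppose $\Gamma$ has finite index in a uniform lattice $G$, and $b_1(\Gamma)\ge2$. For every $\varepsilon>0$, every finite-index subgroup of $\Gamma$ contains a finite-index $\Gamma'\lhd G$ with*
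$$\mu(\Gamma')\ge(1-3\varepsilon)\operatorname{vol}(\mathbb H^3/\Gamma')/6\pi .$$

Sections 4–8 prove this proposition. We first deduce the theorem from it.

### 3.2 From Mahler measure to torsion

**Lemma 3.** *Let $K\subset M'=\mathbb H^3/\Gamma'$ be a possibly empty link, with $\psi$ nonzero on each component. Write $H_1(M')/\mathrm{torsion}=\mathbb Z^b$, and let $X_p$ be the associated $(\mathbb Z/p)^b$-cover of $M'\setminus K$. Then*
$$\limsup_{p\text{ prime}}\ p^{-b}\log|H_1(X_p)_{\rm tors}|\ge\mu(\Gamma').$$

*Proof.* Split $\mathbb Z^b=\ker\psi\oplus\langle t\rangle$ and put $\Delta=(\mathbb Z/p)^{b-1}$. Let $U$ be the first homology of the $\Delta\times\langle t\rangle$-cover of $M'\setminus K$. This cover is (closed surface)$\times\mathbb R$ with finitely many lines removed, each running from one end to the other. So $U$ is free abelian: it is an extension of the homology of the surface by a group of meridians, on which $t$ has finite order. By the Wang sequence, $H_1(X_p)$ and $U/(t^p-1)U$ have the same torsion.

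Choose the sign of $t$ so that it acts as the monodromy. For each character $\chi$ of $\Delta$, the $\chi$-eigenspace of $U\otimes\mathbb C$ has bounded dimension. The eigenvalues $\alpha$ of $t$ on it are roots of a fixed monic polynomial $q(\chi,x)$ whose coefficients are Laurent polynomials in $\chi$. By the chain model, those outside the unit circle are exactly the ones detected by $\det(1-A)$. Jensen's formula and continuity of roots give
$$p^{1-b}\sum_\alpha\log^+|\alpha|\longrightarrow\mu(\Gamma'). \tag{3}$$

Let $O=\mathbb Z[e^{2\pi i/p}]$. As a $\mathbb Z[t]$-module, $U\otimes O$ is a sum of $p-1$ copies of $U$. The sum of its $\Delta$-eigenlattices contains $|\Delta|(U\otimes O)$. In each eigenlattice, take the direct sum of the part where $t^p-1$ is nilpotent and the part where it is injective. The quotient by this sum is killed by the resultant of the two characteristic polynomials. That resultant is a nonzero element of $O$ with uniformly bounded conjugates.

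We obtain an invariant sublattice of index at most $\exp\big((p-1)\cdot Cp^{b-1}\log p\big)$. By the snake lemma, the induced map on cokernels of $t^p-1$ has kernel no larger than this index. Hence
$$\log|H_1(X_p)_{\rm tors}|\ge\sum_{\alpha^p\ne1}\log|\alpha^p-1|-Cp^{b-1}\log p. \tag{4}$$

Habegger [Hab] proved the following. For a fixed Laurent polynomial there is a constant $C$ such that, for all primes $p$ outside a set with $O(x^{1/2})$ elements up to $x$, every nonzero value at $p$-th roots of unity has modulus at least $p^{-C}$. Apply this to $q$ and its $x$-derivatives.

For such a prime, expand $q(\chi,\cdot)$ about a $p$-th root of unity $\zeta$. Its coefficients are bounded, and the first nonzero one has modulus at least $p^{-C}$. So every root other than $\zeta$ is at distance at least $p^{-C'}$ from $\zeta$. It follows that
$$|\alpha^p-1|\ge p^{-C''}\max(1,|\alpha|)^p\qquad\text{whenever }\alpha^p\ne1 .$$
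Now (3) and (4) prove the lemma. ∎

*Proof of the Theorem from Proposition 2.* We show that every finite-index subgroup $G_*$ contains a finite-index normal subgroup of $G$ whose normalized logarithmic torsion is at least $\operatorname{vol}/6\pi$ minus an arbitrarily small error. The chain is then built inductively, and Lê's upper bound [Le2, Theorem 1] gives the limit.

If $G$ is uniform, apply Proposition 2 and then Lemma 3 with $K=\emptyset$. The group $\pi_1X_p$ is characteristic in $\Gamma'$, hence normal in $G$.

Suppose $G$ is nonuniform and torsion-free, and assume $G_*$ is normal. On each cusp, kill a large power of a slope, choosing the power to lie in $G_*$. By Thurston's orbifold Dehn filling theorem, the quotient $\bar G$ is a uniform lattice with covolume close to that of $G$. Covers of $\mathbb H^3/G$ pulled back from torsion-free subgroups of $\bar G$ are complements of the lifted filling cores.

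By §2.1, we can choose a fibered subgroup of $\bar G$ with $b_1\ge2$ in which all these cores are rationally nontrivial in homology. Perturb the fibered class so that it is nonzero on each core. Apply Proposition 2 to $\bar G$, and then Lemma 3 to the link of cores. ∎

## 4. A determinant inequality

For a square matrix $Y$ and a real diagonal matrix $u$, put $Y_u=e^uYe^{-u}$. Let $\mathbb E_Z$ denote the average over diagonal matrices $Z$ with independent entries, uniform on the unit circle.

**Lemma 4.** *Let $Y\in M_n(\mathbb Z\Gamma)$. There is a finite subset of $\Gamma\setminus\{1\}$ such that, for every finite-index $\Gamma'\lhd\Gamma$ avoiding it and every unitary character $\chi$ of $\Gamma'$,*
$$\mathbb E_Z\log|\det(1-ZY^\chi)|\ge[\Gamma:\Gamma']\Big(\inf_{u\in\mathbb R^n}L(Y_u)-n\Big).$$

*Proof.* Put $k=[\Gamma:\Gamma']$, $N=nk$ and $y=Y^\chi$. Define
$$f(u)=\tfrac12\log\det(1+y_u^*y_u)\quad(u\in\mathbb R^N),\qquad f_\infty(u)=\tfrac12\log\operatorname{Det}(1+Y_u^*Y_u)\quad(u\in\mathbb R^n).$$

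*Step 1: Gurvits's inequality.* The polynomial $\det(1-Zy)$ has degree at most one in each variable. Its coefficients are, up to sign, the principal minors $\det y_{SS}$. Repeated use of Jensen's formula gives
$$\mathbb E_Z\log|\det(1-Zy)|\ge\max_S\log|\det y_{SS}|.$$

For positive semidefinite $N\times N$ matrices $P_1,\dots,P_N$, Gurvits [Gur] proved that the coefficient of $x_1\cdots x_N$ in $\det(\sum x_iP_i)$ is at least
$$\frac{N!}{N^N}\,\inf_{x>0}\frac{\det(\sum x_iP_i)}{x_1\cdots x_N}.$$
Apply this to $\det(X+y^*Xy)$, where $X=\operatorname{diag}(x_i)$. By Cauchy–Binet, the coefficient is $\sum_S|\det y_{SS}|^2$. Thus
$$\mathbb E_Z\log|\det(1-Zy)|\ge\inf f-\tfrac12N\log(2e).$$
Since $\frac12\log(2e)<1$ and $f_\infty(u)\ge L(Y_u)$, it remains to prove that $\inf f\ge k(\inf f_\infty-o(1))$, uniformly in $\chi$, as the avoided set grows.

*Step 2: coercivity.* Delete the entries of $Y$ that lie on no cycle of its support graph on $\{1,\dots,n\}$. This leaves $\det(1-Zy)$ unchanged. It does not decrease $\inf f_\infty$, because the new matrix is a norm limit of matrices $Y_u$. So we may assume that the support graph carries a strictly positive circulation.

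As the avoided set grows, larger and larger balls in the weighted graph of $y$ agree with those of $Y$ acting on $\ell^2(\Gamma)^n$, up to diagonal unitary conjugation. In particular, the nonzero entries of $y$ have modulus at least $1$. Also $f(u)/k\to f_\infty(u)$ for each $u\in\mathbb R^n$, lifted to $\mathbb R^N$.

Let $\|\nabla u\|=\sum|u_p-u_q|$, summed over the edges $p\to q$ of the graph of $y$. The lifted circulation shows that $\sum(u_p-u_q)^+$ is at least a fixed multiple of $\|\nabla u\|$. The graph has bounded degree, so its edges split into boundedly many classes, each of which spans a monomial submatrix of $y$. By Cauchy–Binet, $e^{f(u)}$ dominates every minor of $y_u$. Hence
$$f(u)\ge c\|\nabla u\|, \tag{5}$$
where $c>0$ depends only on $Y$. Passing to the limit shows that $f_\infty$ attains its minimum, say at $u_*$.

*Step 3: convexity.* The function $f$ is convex, again by Cauchy–Binet. Put $a=y_{u_*}$. The derivative of $f$ at $u_*$ in a direction $w$ is $\sum J_{pq}(w_p-w_q)$, where
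$$J_{pq}=\operatorname{Re}\big(a_{pq}\,[(1+a^*a)^{-1}a^*]_{qp}\big).$$
By polynomial approximation, the $J_{pq}$ converge uniformly to the corresponding numbers for $Y$. Those numbers form a circulation, because $u_*$ is a critical point of $f_\infty$. Therefore
$$f(u_*+w)\ge f(u_*)-o(1)\|\nabla w\|.$$
For a suitable constant $C$, (5) gives $f(u_*+w)\ge f(u_*)$ whenever $\|\nabla w\|\ge Ck$. Together these show that $\inf f\ge f(u_*)-o(k)$. ∎

## 5. Walls

By Thurston [Th] and Fried [FLP, Exposé 14], the closed fibered cone of $\psi$ has two descriptions. It is the set of classes that are nonnegative on all cycles of $\Phi$. It is also the set where the Thurston norm equals $-e$, where $e$ is the Euler class of the fibration.

Call a closed, connected, embedded, cooriented surface *positive* if it is quasi-Fuchsian and homologically nontrivial, and each of its elevations to each finite cover lies in the closed fibered cone of that cover.

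**Lemma 5.** *Every nonzero integral class on the boundary of the cone is represented by a disjoint union of positive surfaces.*

*Proof.* Take an incompressible norm-minimizing representative with no null-homologous component. Each component $S$ satisfies $-e(S)\le-\chi(S)$. The sums of the two sides agree, so equality holds for each component. This equality passes to elevations, which therefore lie in the closed cones.

No component is a fiber, since otherwise the total class would lie in the interior of the cone. By Thurston and Bonahon, each component is quasi-Fuchsian. ∎

A *wall* is a lift of a positive surface to $\mathbb H^3$.

**Lemma 6.** *Given finitely many positive surfaces, there is a constant $R_0$ and an equivariant assignment of a vertex set $W^+\subset\tilde\Phi$ to each of their walls $W$, with two properties. No edge leaves $W^+$. Outside the $R_0$-neighborhood of $W$, the set $W^+$ agrees with the positive side of $W$.*

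*Proof.* Choose $R_0$ so that any path with both ends on $W$ stays within $R_0$ of $W$. Call a vertex *deep* if it is farther than $R_0$ from $W$. We claim that no path goes from a deep positive vertex to a deep negative one.

Otherwise, extend such a path to a periodic line $\ell$, with translation $g$. Then $\ell$ meets $W$ only between those two vertices, with total intersection number $-1$. The translates of $W$ that meet $\ell$ form finitely many $\langle g\rangle$-orbits. By separability of $\langle g\rangle\operatorname{Stab}(W)$, there is a finite-index subgroup containing $g$ whose translates of $W$ meet $\ell$ only in the orbit $\langle g\rangle W$. In that cover, an elevation has intersection number $-1$ with a cycle. This contradicts positivity.

Now let $W^+$ be the set of vertices reachable from deep positive vertices. ∎

An edge *crosses* $W$ if it enters $W^+$. A path crosses each wall at most once. For a family of walls invariant under a finite-index subgroup $\Gamma'$, counting crossings gives a nonnegative cocycle on $\tilde\Phi/\Gamma'$. It represents the integral class dual to those walls.

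A periodic line determines a periodic point of the plane, namely the intersection of its tiles. Call the line, or its cycle, *regular* if this point is nonsingular. The point then lies in the interior of each of these tiles. All but finitely many primitive cycles are regular.

**Lemma 7.** *Let $\varepsilon>0$. After passing to a finite cover $M$, there is a nonempty disjoint union $F$ of positive surfaces, and a drawing of $\Phi$ that meets $F$ only transversely and positively, such that*
$$\log\operatorname{Det}(1-A_F)\le\varepsilon\operatorname{vol}(M)/6\pi .$$
*Here $A_F$ is the part of $A$ given by the edges that miss $F$.*

*Proof.* Since $b_1\ge2$, there is a positive surface $S$. Some periodic line, with translation $g$, crosses one of its walls $W$. No power of $g$ stabilizes $W$. By ping-pong, $\langle\operatorname{Stab}W,g^n\rangle$ is a free product for some $n$, so it has infinite index. By separability, it lies in subgroups $\Gamma'$ of arbitrarily large finite index.

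Let $\theta$ be the crossing cocycle of the family $\Gamma'W$. Its total weight $\Theta$ on $\tilde\Phi/\Gamma'$ is independent of $\Gamma'$. Let $s$ be the minimum of $\psi/\theta$ over cycles with $\theta>0$. Then $s\le\psi(g^n)$. The rational class $\psi-s\theta$ lies on the boundary of the cone. It is nonzero, because $\theta$ vanishes on $\pi_1S$ and $\psi$ does not. Let $\varphi$ be a positive integral multiple of it, and represent $\varphi$ by a surface $F$ as in Lemma 5.

A simple cycle with $\varphi=0$ has length at most $s\Theta$, and contains one of the at most $\Theta$ edges with $\theta>0$. So only boundedly many vertices lie on such cycles. Once all crossings with $F$ are positive, these are exactly the cycles of $A_F$. Hence $\log\operatorname{Det}(1-A_F)$ stays bounded while the volume tends to infinity.

It remains to redraw $\Phi$. Choose a regular cycle $\gamma$ with $\varphi(\gamma)>0$. Since $\varphi$ vanishes on the stabilizers of $F$-walls, both ends of each lift of $\gamma$ leave every neighborhood of every $F$-wall.

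Given a vertex $v$, select the positive side of an $F$-wall $W$ if $v\in W^+$, and the negative side otherwise. Any two selected sides meet. If they have the same sign, this follows by considering a line through $v$ that begins and ends along lifts of $\gamma$. If $v\in W^+\setminus W'^+$, then $v$ has an ancestor that is deep positive for $W$ but not for $W'$, so again the selected sides meet.

All but finitely many selected sides contain $v$. In the tree dual to the $F$-walls, the selected sides therefore determine a unique complementary region. Move $v$ into that region, equivariantly. Each edge can now be drawn to meet only the walls it crosses, once each and positively. ∎

From now on, fix $M=\mathbb H^3/\Gamma$, $F$, $\varphi$ and $\gamma$ as in this lemma, and put $\tau=\operatorname{vol}(M)/6\pi$.

Subdivide $\Phi$ at the set $E$ of its intersection points with $F$. Length still counts original edges: the first piece of each edge carries its sign and its unit of length. Lemma 6 holds equally for the subdivided graph.

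Let $P$ be the $E\times E$ matrix that sums the weights of first-return paths to $E$. Taking a Schur complement gives
$$\operatorname{Det}(1-A)=\operatorname{Det}(1-A_F)\operatorname{Det}(1-P).$$
For $|z|=1$, the trace-preserving automorphism $g\mapsto z^{\varphi(g)}g$ takes $P$ to a diagonal unitary conjugate of $zP$. So (2) gives
$$h(P)=\log\operatorname{Det}(1-P)\ge(1-\varepsilon)\tau. \tag{6}$$

## 6. Finitely many inputs and outputs detect the volume

A *singular line* is the set of tiles containing a given singular point of the plane. Singular lines are periodic and fall into finitely many $\Gamma$-orbits.

**Lemma 8.** *Fix $r>0$.*

*(a) There is $r'$ with the following property. Suppose two paths start at tiles $u,u'$ of the same level, at distance at most $r$, and end at the same tile. If a tile $v$ of the first path is not on the second, then some singular line passes within $r'$ of both $u$ and $v$.*

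*(b) Let $(v_n)$ be the tiles of a lift of $\gamma$. For all large $n$, any path that passes within $r$ of both $v_{-n}$ and $v_n$ passes through $v_0$.*

*Proof.* (a) Say that $u$ has level $0$ and $v$ has level $n$. A vertical segment through the interior of the final tile crosses all tiles of both paths. Its portion between $u$ and $u'$ has bounded $d_0$-length and meets a horizontal side of $v$. That side lies on a prong, at bounded horizontal $d_n$-distance from a singular point. The horizontal $d_0$-distance is no larger. This singular point gives the required line.

(b) A point in the intersection of the tiles of the path is at bounded distance from the periodic point, at levels near $-n$ and near $n$. Its vertical and horizontal $d_0$-distances from the periodic point are therefore exponentially small in $n$. So it lies in the interior of $v_0$. ∎

For an $F$-wall $W$ and a vertex $y$, define a column vector $\kappa_W(y)$ indexed by $E$. Its $e$-entry is the sum of the weights of all paths to $y$ from lifts of $e$ on $W$. These paths lie in a bounded neighborhood of $W$, which is finite modulo $\operatorname{Stab}W$. So $\kappa_W(y)\in\mathcal D^E$.

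Let $y$ be a tile reachable from $W$, and let $\bar y$ be a nearest point of $W$. Call $y$ *far* if $d(y,W)$ exceeds a large fixed constant. For far $y$, quasiconvexity implies that every path from $W$ to $y$, or to a descendant of $y$, passes uniformly close to $\bar y$. Hence there is a level, below that of $y$, at which all these paths occupy tiles uniformly close to $\bar y$. This has two consequences.

1. The columns $\kappa_W(y)$ of far tiles fall into finitely many classes modulo right multiplication by $\pm\Gamma$. Indeed, $\kappa_W(y)=\sum_u\kappa_W(u)\operatorname{weight}(u\to y)$, where $u$ ranges over a bounded set of tiles near $\bar y$, and each path $u\to y$ is unique.

2. Call a far tile $y$ *exceptional* if a singular line passes within a suitable fixed distance of both $y$ and $\bar y$. By Lemma 8(a), **if a far tile $y$ is not exceptional, then every path from $W$ to a descendant of $y$ passes through $y$**.

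Choose finitely many far, nonexceptional pairs $(W_i,y_i)$, $i\in I$, that represent all classes of nonexceptional columns. Call them *outputs*. Let $C$ be the matrix with columns $\kappa_{W_i}(y_i)$.

We may arrange that every component of $F$ occurs among the outputs. Some cycle crosses it, because it is homologically nontrivial. The descendants of a far tile grow exponentially in number, while only boundedly many at each level are exceptional.

Reversing time, choose *inputs* $(W'_j,y'_j)$, $j\in J$, in the same way. Let $B$ be the matrix whose $j$-th row sums the paths from $y'_j$ to $W'_j$.

**Proposition 9.** $L(BP^mC)\ge m(1-\varepsilon)\tau-O(1)$ *as $m\to\infty$.*

*Proof.* Call a row vector $c\in\mathcal D^E$ *slow* if $L(cP^n)$ is bounded in $n$. The slow rows form a $P$-invariant left subspace $\mathcal S$. We claim that $cC=0$ implies $c\in\mathcal S$.

A column of $P^n$ is a convergent sum of columns $\kappa_W(y)$. Here $y$ is a fixed lift of a point of $E$, and $W$ runs over the $F$-walls whose $\varphi$-height is $n$ below that of $y$. For large $n$, the tile preceding $y$ is far from $W$. If it is not exceptional, then $c\,\kappa_W(y)=0$.

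The number of exceptional terms is bounded independently of $n$. Indeed, there are finitely many $\Gamma$-orbits of pairs consisting of an $F$-wall and a nearby singular line. Along each singular line, the $\varphi$-height is linear up to bounded error. So for large $n$, only boundedly many points $y$ near that line have height $n$ above the wall.

By consequence 1, $cP^n$ is then a fixed row over $\mathcal D$ multiplied by a matrix over $\mathbb Z\Gamma$ of bounded $\ell^1$-norm. This proves the claim.

Symmetrically, every column $x$ with $Bx=0$ is slow. Let $\mathcal T$ be the annihilator of the slow columns. It is $P$-invariant and contained in the row space of $B$.

Consider the invariant filtration $\mathcal S\cap\mathcal T\subset\mathcal T\subset\mathcal D^E$. On the first and last subquotients, the powers of $P$ have bounded $L$. So $h\le0$ on them, by (1). The matrix $X$ of $P$ on $\mathcal T/(\mathcal S\cap\mathcal T)$ therefore satisfies $h(X)\ge h(P)$.

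A basis of this middle subquotient lifts to the rows of a matrix $B'B$. Its coordinate map extends to a linear map on $\mathcal D^E$ that kills $\mathcal S$. That map kills the left kernel of $C$, so it has the form $CC'$. Thus
$$X^m=B'(BP^mC)C',$$
with $B'$ and $C'$ independent of $m$. Now apply (1) and (6). ∎

Choose $0<\delta<1$ with $L_\delta(P)\le\varepsilon\tau$. Subadditivity of $L_\delta$ gives
$$\int_\delta^\infty\log^+s_x(BP^mC)\,dx\ge m(1-2\varepsilon)\tau-O(1). \tag{7}$$
Put $\beta=\delta/(2|I|+2|J|)$, and fix an integer $D>\beta^{-2}\log4$.

## 7. The covers

### 7.1 Tubes

For each triple $t=(i,j,k)\in I\times J\times\{1,\dots,D\}$, choose two rays:

- a forward ray from $W_i$ through $y_i$ that eventually follows a lift of $\gamma$;
- a backward ray from $W'_j$ through $y'_j$ that eventually follows a lift of $\gamma$.

We require the rays attached to a given component of $F$ to have distinct endpoints modulo the wall stabilizer. This is possible for the following reason. There are infinitely many such continuations from a given far tile. Their endpoints are distinct, by Lemma 8(b) and uniqueness of paths. They lie in a compact subset of the domain of discontinuity of the stabilizer, so they meet infinitely many orbits.

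Project the two rays to $M$. Truncate them at a common vertex of $\gamma$, and join them by $2N$ turns around $\gamma$. The resulting path from $F$ to $F$ is the *tube* $t$. The vertex after $N$ of these turns is its *gate*.

Let $\Lambda$ be the abstract complex obtained by attaching the tubes to $F$ at their endpoints. It is connected and maps to $M$.

For large $N$, the universal cover $\tilde\Lambda$ maps to $\mathbb H^3$ by a quasi-isometric embedding, **with constants independent of $N$**. Indeed, a wall together with all translates of its infinite rays is quasi-isometrically embedded, because the rays have distinct endpoints in the domain of discontinuity. Every geodesic segment in $\tilde\Lambda$ of length at most $N/2$ lies in a piece of such a configuration. The local-to-global principle for quasigeodesics now applies. In particular, $H=\pi_1\Lambda$ is a quasiconvex subgroup of $\Gamma$.

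The *marked points* of $\tilde\Lambda$ are the gates, together with the lifts of points of $E$ on its walls.

**Lemma 10.** *For large $N$, let $\alpha$ be a path of $\tilde\Phi$ between two marked points of $\tilde\Lambda$. The geodesic of $\tilde\Lambda$ between these points runs forward along tubes. The marked points on $\alpha$ are exactly the gates on this geodesic and one point on each of its walls.*

*Proof.* The two paths fellow-travel with uniform constants. Since the level increases along $\alpha$, the geodesic traverses each half-tube forward. By Lemma 8(b), $\alpha$ passes through each gate on the geodesic. It must also cross each intermediate wall, because the adjacent gates lie on opposite sides of that wall. It meets any wall at most once.

Suppose $\alpha$ passes through some marked point. Split $\alpha$ there and apply the first assertion to both parts. In the tree of walls and tubes, a concatenation of forward paths does not backtrack. So the point is one of those listed. ∎

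Since $\varphi(\gamma)>0$, some $F$-wall $W_t$ crosses a chosen lift of tube $t$ within one period of its gate. For large $N$,
$$W_t\text{ meets }\tilde\Lambda\text{ in exactly one point.} \tag{8}$$
Indeed, it meets that tube only once. A second intersection with $\tilde\Lambda$ would force $W_t$ to fellow-travel a lift of $\gamma$ for a distance comparable to $N$. This is impossible for large $N$.

### 7.2 A cover that isolates the tubes

The class $\psi$ is a positive combination of classes on the boundary of the cone. By Lemmas 5 and 6, we can fix finitely many positive surfaces such that every path of length $\ell$ crosses at least $c\ell-c'$ of their walls, with $c>0$. In this subsection, "wall" refers to this family.

Choose $R_1>R_0$ so that any edge crossing a wall lies within $R_1$ of it. Call a wall *near* if it comes within $R_1$ of $\tilde\Lambda$. A path with both ends on $\tilde\Lambda$ crosses only near walls.

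Conversely, there is a constant $R$ such that **a path starting on $\tilde\Lambda$ and crossing only near walls stays within distance $R$ of $\tilde\Lambda$**. To see this, let $x$ be its first vertex at distance at least $R$, and consider the preceding subpath of length $\ell$, where $\ell\ll R$. Each wall crossed there comes close both to $x$ and to $\tilde\Lambda$. By quasiconvexity, it passes close to the projection of $x$ to $\tilde\Lambda$, within a distance independent of $\ell$ and $R$. Only boundedly many walls do so. This is a contradiction for large $\ell$.

Fix $R'$ larger than $R+R_1$ plus the length of any edge. Choose a finite-index subgroup $\Gamma_1<\Gamma$ containing $H$ such that:

- for $g\in\Gamma_1\setminus H$, the translate $g\tilde\Lambda$ is farther than $R'$ from $\tilde\Lambda$;
- if a $\Gamma_1$-translate of a near wall comes within $R'$ of $\tilde\Lambda$, then it is itself near.

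Each condition excludes finitely many double cosets. They can be met because $H$ and the products $H\operatorname{Stab}(W)$ are separable.

Let $M_1=\mathbb H^3/\Gamma_1$, and let $d$ be its degree over $M$. The surface $F\subset\Lambda$ embeds in $M_1$.

Call a wall *forbidden* if it is not a $\Gamma_1$-translate of a near wall. Call an edge or path *open* if it crosses no forbidden wall. We have shown two things:

- every path between marked points of $\tilde\Lambda$ is open;
- an open path starting on $\tilde\Lambda$ stays within $R$ of it, and so meets no other $\Gamma_1$-translate of $\tilde\Lambda$.

Thus Lemma 10 describes all open paths between marked points in $M_1$.

### 7.3 Inserting a long slab

For $m\ge2$, let $V^m$ consist of $m$ consecutive copies of $M$ cut along $F$, glued as in the infinite cyclic cover. Cut $M_1$ along its embedded copy of $F$ and insert $V^m$. The result is a cover $M_m=\mathbb H^3/\Gamma_m$ of $M$, of degree $d+m$. It is connected, because tubes join the outgoing side of every component of $F$ to the incoming side of every component.

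Perform the same insertion in $\Lambda$ to obtain $\Lambda_m\to M_m$. Consider the splittings along the two ends of the slab. The map is injective on vertex groups and bijective on edge groups. It is therefore injective on fundamental groups and on Bass–Serre trees. The group $H_m=\pi_1\Lambda_m$ is a finitely generated nontrivial free product, so it is quasiconvex.

The $R_1$-neighborhoods of the forbidden surfaces in $M_1$ miss $F$. These surfaces therefore persist in $M_m$, and are crossed by the same edges as before. They define an integral class $\eta$ on $M_m$, with a nonnegative cocycle that vanishes exactly on the open edges. All inserted edges are open.

A *return* is an open path in $M_m$ from a gate to a gate, with no gate in between. By Lemma 10 and consequence 2 of Section 6, a return from tube $(i,j,k)$ to tube $(i',j',k')$ has three parts:

1. It follows the first tube from its gate to $y'_j$.
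2. It goes from $y'_j$ to $F$, across the slab, and from $F$ to $y_{i'}$.
3. It follows the second tube from $y_{i'}$ to its gate.

Call the second part the *middle* of the return. The sum of the weights of all possible middles is exactly the $(j,i')$-entry of
$$Q=BP^mC.$$
Each return is homotopic, relative to its endpoints, to a path in $\Lambda_m$ consisting of two half-tubes and a path in the slab.

### 7.4 Independent phases in regular covers

**Lemma 11.** *Every finite-index subgroup of $\Gamma_m$ contains a finite-index $\Gamma'\lhd G$ with the following property. For each elevation $\Lambda'$ of $\Lambda_m$ to $\mathbb H^3/\Gamma'$ and each gate $p$ of $\Lambda'$, there is a class $\theta_p\in H^1(\Gamma';\mathbb Z)$ whose restriction to $\Lambda'$ counts signed passages through the tube of $p$.*

*Proof.* The wall $W_t$ lies in a lift of $M_1\setminus F$, which is unchanged by the insertion. By (8) and injectivity on Bass–Serre trees, $W_t$ meets $\tilde\Lambda_m$ in exactly one point. So $S_t=\operatorname{Stab}_\Gamma W_t$ meets $H_m$ trivially.

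The translates of $W_t$ that meet $\tilde\Lambda_m$ form finitely many $H_m$-orbits. By separability of $H_mS_t$, every sufficiently deep normal subgroup $\Gamma'$ has the following property: if $g\in\Gamma'$ and $gW_t$ meets $\tilde\Lambda_m$, then $g=hs$ with $h\in H_m$ and $s\in S_t$.

Choose such a $\Gamma'$ by Lemma 1, simultaneously for all $t$. Then $hs\in\Gamma'$ forces $h\in\Gamma'$. Hence the closed surface $W_t/(S_t\cap\Gamma')$ meets $\tilde\Lambda_m/(H_m\cap\Gamma')$ in exactly one point. Its dual is the required class for one gate. Deck transformations give the classes for all other gates. ∎

## 8. Proof of Proposition 2

Fix $m$, and let $T$ be large in terms of $m$. Identify $\mathbb Z/T$ with $\{0,\dots,T-1\}$.

Choose permutations $\sigma_1,\dots,\sigma_D$ of this set such that, for any two subsets $X,X'$ of size at least $\beta T$, some $\sigma_k(X)$ meets $X'$. Random permutations fail with probability at most $4^Te^{-D\beta^2T}<1$, so such a choice exists.

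Define a matrix $Y$ over $\mathbb Z\Gamma_m$, indexed by pairs $(t,b)$ where $t$ is a tube and $0\le b<T$. For $t=(i,j,k)$, the entry from $(t,b)$ to $(t',b')$ is the sum of the weights of the returns from $t$ to $t'$ whose middle has length exactly $b'-\sigma_k(b)$. The size of $Y$ is $n=|I||J|DT$.

### Step 1: every diagonal scaling of $Y$ is large

Let $Q_T$ be the matrix whose $((j,a),(i,b))$-entry sums the middles from $y'_j$ to $y_i$ of length $b-a$. Up to diagonal unitary factors, $Y$ is obtained from $Q_T$ by repeating rows and columns. The index $((i,j,k),b)$ uses row $(j,\sigma_k(b))$ and column $(i,b)$.

The matrix $Q$ is a submatrix of $(1-A_\Psi)^{-1}$, for a finite graph $\Psi$ that depends on $m$. Tensoring each edge of length one with the nilpotent $T\times T$ shift produces $Q_T$. Using the cyclic shift instead produces a matrix $Q_T^\circ$. The two shifts differ by rank one, so $Q_T-Q_T^\circ$ has von Neumann rank $O_m(1)$.

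Diagonalize the cyclic shift and use the automorphisms $g\mapsto z^{\psi(g)}g$. This shows that
$$s_x(Q_T^\circ)=s_{x/T}(Q).$$

Now fix $u\in\mathbb R^n$. Let $U(j,a)$ be the largest value of $u$ among indices that use row $(j,a)$. Let $V(i,b)$ be the smallest value among indices that use column $(i,b)$. Then
$$V(i,b)\le U(j,\sigma_k(b))\qquad\text{for all }i,j,k,b.$$
Let $c$ be the least number such that, for some $j_0$, at least $\beta T$ values of $a$ satisfy $U(j_0,a)\le c$. For each $j$, fewer than $\beta T$ values of $a$ have $U(j,a)<c$. By the choice of the permutations, for each $i$, fewer than $\beta T$ values of $b$ have $V(i,b)>c$.

Delete these rows and columns from $Q_T$. There are at most $\delta T/2$ of them. The remaining matrix is a submatrix of $Y_u$ multiplied on both sides by diagonal contractions. For large $T$, after padding with zeros, it differs from $Q_T^\circ$ by rank at most $\delta T$. Thus (7) gives
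$$\inf_uL(Y_u)\ge T\int_\delta^\infty\log^+s_x(Q)\,dx\ge T\big(m(1-2\varepsilon)\tau-O(1)\big), \tag{9}$$
where the $O(1)$ is independent of $m$ and $T$.

### Step 2: choosing $\Gamma'$

Cut $\Lambda_m$ at its gates and take the $\mathbb Z/T$-cover defined by $\psi$. Number the sheets over the cut ends so that a return whose middle has length $\ell$ goes from sheet $a$ to sheet $a+\ell$. Reglue at the gate of tube $(i,j,k)$, joining arriving sheet $b$ to departing sheet $\sigma_k(b)$. This gives a $T$-sheeted cover of $\Lambda_m$.

Use Lemma 11 to choose $\Gamma'\lhd G$ inside the prescribed finite-index subgroup. Take it deep enough that Lemma 4 applies to $Y$ and $\Gamma'\lhd\Gamma_m$. By separability, we may also require the $T$-sheeted cover to become trivial on every elevation $\Lambda'$.

The $T$ sections over $\Lambda'$ give $T$ *labelings* $p\mapsto b(p)$ of its gates. Together they take each value exactly once at each gate. For a gate $p$ of type $(i,j,k)$, put $a(p)=\sigma_k(b(p))$. Then every lifted return from $p$ to $q$, with middle of length $\ell$, satisfies
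$$\ell+a(p)-b(q)\equiv0\pmod T. \tag{10}$$
The matrix $Y^\chi$ is a direct sum of blocks $Y^\chi_{\Lambda',b}$, one for each elevation and each of these labelings.

### Step 3: comparing $\mu(\Gamma')$ with $Y$

Haar measure on the character torus is invariant under $\chi\mapsto\chi w^\eta$ for $|w|=1$. After this substitution, $\det(1-A^\chi)$ is a polynomial in $w$. Its constant term is the determinant of the open subgraph. By Jensen's formula, $\mu(\Gamma')$ is at least the logarithmic Mahler measure of that determinant.

This determinant factors over the strongly connected components of the open subgraph. Each factor is a nonzero integer Laurent polynomial, so it has nonnegative logarithmic Mahler measure. We may therefore discard the components that contain no gate. Each remaining component contains gates of only one elevation. For an elevation $\Lambda'$, let $\Omega$ be the union of its components.

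On a cycle of $\Omega$, the class $\theta_p$ counts visits to $p$. For cycles through a gate, this follows from Lemma 11, because returns are homotopic into $\Lambda'$. For any other cycle, splice it into a cycle through a gate and subtract.

Replace $\chi$ by $\chi z^\psi\prod_pZ_p^{\theta_p}$, and average over $z$ and the $Z_p$ on the unit circle. This does not change the Mahler measure of $\det(1-A_\Omega^\chi)$. It multiplies the weight of each cycle by $z^{\text{length}}$, and by $Z_p$ for each visit to $p$.

Fix a labeling. Let $n_p$ be the length of the tube of $p$ between its tiles $y_i$ and $y'_j$. Make the further measure-preserving substitution
$$Z_p\longmapsto Z_p\,z^{\,a(p)-b(p)-n_p}.$$
For a cycle through gates, the exponent of $z$ is now the sum of the numbers $\ell+a(p)-b(q)$ over its returns. By (10), each such number is a multiple of $T$. It is greater than $-T$, so it is nonnegative. It is zero exactly for the returns counted by $Y^\chi_{\Lambda',b}$. Cycles that miss the gates have positive exponent.

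The determinant is therefore a polynomial in $z$. Taking the Schur complement onto the gates shows that its constant term is $\det(1-ZY^\chi_{\Lambda',b})$. Apply Jensen's formula in $z$, and sum over the elevations and the $T$ labelings. We obtain
$$T\mu(\Gamma')\ge\int\mathbb E_Z\log|\det(1-ZY^\chi)|\,d\chi .$$

### Conclusion

The ratio $n/T=|I||J|D$ is independent of $m$. Lemma 4 and (9) therefore give
$$\mu(\Gamma')\ge[\Gamma_m:\Gamma']\big(m(1-2\varepsilon)\tau-O(1)\big).$$
On the other hand,
$$\operatorname{vol}(\mathbb H^3/\Gamma')/6\pi=[\Gamma_m:\Gamma']\,(m+d)\,\tau .$$
Neither $d$ nor the $O(1)$ term depends on $m$. Taking $m$ large proves Proposition 2, and with it the Theorem. ∎
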